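# Homogeneous, hereditarily equivalent continua other than the pseudo-arc

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct $2^{\aleph_0}$ pairwise non-homeomorphic hereditarily indecomposable metric continua, each of which is homogeneous and homeomorphic to all of its nondegenerate subcontinua. None is a continuous image of the pseudo-arc. Thus the arc and the pseudo-arc are not the only hereditarily equivalent continua, and the pseudo-arc is not the only homogeneous tree-like continuum.

## 1. Introduction

A *continuum* is a nonempty compact connected metric space. It is

- *homogeneous* if its homeomorphism group acts transitively;
- *hereditarily equivalent* if it is homeomorphic to each of its nondegenerate subcontinua;
- *hereditarily indecomposable* if any two intersecting subcontinua are nested;
- *chainable* (*tree-like*) if it admits maps to $[0,1]$ (to finite trees) with arbitrarily small fibres.

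We answer two classical questions about nondegenerate continua.

**Problem A.** Are the arc and the pseudo-arc the only hereditarily equivalent continua?

Mazurkiewicz [16] asked in 1921 whether the arc is the only one. Moise [19] added the pseudo-arc, which is the unique hereditarily indecomposable chainable continuum [3]. Any further example must be hereditarily indecomposable (Henderson [9]), tree-like (Cook [7]) and non-planar (Hoehn and Oversteegen [13]). The problem is stated as open in [13] and [21].

**Problem B.** Is the pseudo-arc the only homogeneous tree-like continuum?

Bing [2, 4] proved that the pseudo-arc is the unique homogeneous chainable continuum. A homogeneous continuum is tree-like if and only if it is hereditarily indecomposable (Rogers [20], Krupski and Prajs [15]). Rogers's theorem was recently extended to continuous homogeneity [5]. Hoehn and Oversteegen [12] answered Problem B affirmatively for plane continua and for continua of span zero. The general case is their Question 1.

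Both answers are negative.

**Theorem 1.** *There are $2^{\aleph_0}$ pairwise non-homeomorphic nondegenerate hereditarily indecomposable continua $X$ with the following properties.*

*(a) For any nondegenerate subcontinua $K,K'\subset X$ and points $x\in K$, $x'\in K'$, some homeomorphism $K\to K'$ sends $x$ to $x'$.*

*(b) $X$ is not a continuous image of a chainable continuum.*

By (a), these continua are homogeneous and hereditarily equivalent. They are therefore tree-like [7] and embed in $\mathbb R^3$. They contain neither an arc nor a pseudo-arc. They also have positive span, since a nondegenerate hereditarily indecomposable continuum of span zero is a pseudo-arc [12]. This answers Ingram's question whether every homogeneous tree-like continuum has span zero (see [12, §8]).

**Method and credit.** The starting point is the method of Hoehn and Maldonado-Garcia [11], which develops [10]. They iterate a substitution that records a label in the heights to which a path climbs the legs of a star. They then show that the combinatorial trace of a fine cover passes through the substitution *with its tolerance $\delta$ unchanged* [11, Definition 7.2, Proposition 6.4, Lemma 7.3].

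We design a substitution that has this lossless property and is also a contraction in each variable separately. Losslessness obstructs chainability (§4). Contraction makes the infinitely iterated substitution a continuous product (§3), and this permits an amalgamation theorem (§§5–6).

The dimension reduction in §2 adapts the deterministic coin tossing of Cole and Vishkin [6]. The spaces in §3 are topological analogues of the hierarchical noises of Tsirelson and Vershik [23]. The use of minima in §4 recalls Rosenholtz [22]. The limit construction in §7 follows the approximate back-and-forth method of Mioduszewski [18] and projective Fraïssé theory [1, 14].

**Conventions.** Maps are continuous. Euclidean spaces carry the maximum norm. The letter $d$ denotes a fixed metric on the space at hand, and also the uniform distance between maps. Spaces of compact sets carry the Hausdorff metric. A cover has *order at most two* if no point lies in three of its members.

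## 2. The substitution

Call two vectors *far* if their distance exceeds $1/3$. Let
$$\Sigma=\{t\mathbf e_j:0\le t\le1,\ 1\le j\le 8\}\subset[0,1]^8$$
be the star with eight legs. Let $\Sigma_0$ consist of legs $1,\dots,7$, and let $\Sigma_1$ consist of legs $1,\dots,6,8$. We use three kinds of maps.

**Averaging.** Put $\ell_0=8\binom{18}2$. Let $V:\Sigma^{18}\to[0,1]^{\ell_0}$ list the vectors $(x_i+x_j)/2$ for $i<j$. It is $\frac12$-Lipschitz in each variable. There are 16 choices of a coordinate and a sign, so the pigeonhole principle gives:

**(2.1)** If $x_i,x_i'$ are far for at least 17 indices $i$, then $V(x),V(x')$ are far.

**Reduction.** For $3\le\ell<\ell_0$, choose distinct vertices $v_1,\dots,v_{\ell+1}$ of $[0,1]^{\ell-1}$. Choose Lipschitz functions $\lambda_j:[0,1]^{\ell-1}\to[0,1]$, equal to 1 at distance at most $1/3$ from $v_j$ and to 0 at distance at least $1/2$. At each point at most one of them is nonzero. Define
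$$R_\ell:[0,1]^{\ell+1}\times[0,1]^{\ell-1}\to[0,1]^\ell,\qquad R_\ell(z,p)=\Big(p,\sum_j\lambda_j(p)z_j\Big).$$
We call $p$ the *control*.

**(2.2)** If $z,z'$ are far, there is $p$ such that $R_\ell(z,p)$ is far from $R_\ell(z',p')$ for every $p'$.

Indeed, take $p=v_j$, where $|z_j-z'_j|>1/3$. Either $p'$ is far from $p$, or the last coordinates of the two outputs are $z_j$ and $z'_j$.

**Graded heights.** For $i\in\{0,1\}$ define $\Gamma_i:[0,1]^3\times[0,1]\to\Sigma_i$ as follows. As the control $p$ runs through the $j$th eighth of $[0,1]$, the point $\Gamma_i(z,p)$ moves at constant speed from $0$ to $H_j\mathbf e_j$ and back, where
$$(H_1,\dots,H_8)=(z_1,\,z_2,\,z_3,\,1-z_1,\,1-z_2,\,1-z_3,\,1-i,\,i).$$

**(2.3)** If $z,z'$ are far, there is $p$ such that $\Gamma_i(z,p)$ is far from $\Gamma_{i'}(z',p')$ for all $i,i',p'$.

Indeed, $H_j(z)>H_j(z')+1/3$ for some $j\le6$. Take the midpoint of the $j$th eighth.

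We now define $F_0,F_1:\Sigma^n\to\Sigma$. To compute $F_i$, apply $V$ to the first 18 arguments, and then apply $R_{\ell_0-1},\dots,R_3,\Gamma_i$ in turn. The remaining arguments supply the controls. They are divided into consecutive *stretches*, one for each of these maps, in the same order. Each real coordinate of a control has its own group of arguments in the relevant stretch, and equals the mean of their first coordinates.

The maps $R_\ell$ and $\Gamma_i$ are 1-Lipschitz in $z$ and Lipschitz in $p$. By taking the groups large enough, we fix $n$ so that:

**(2.4)** Each $F_i$ is $\frac12$-Lipschitz in each variable separately.

The controls of $R_4$ and $R_3$ can make any chosen coordinate of the output of $R_3$ equal to 0 or to 1. Hence:

**(2.5)** $F_i(\Sigma^n)=\Sigma_i$, and every value is attained on a tuple of points of leg 1.

## 3. Objects and cylinders

Fix $\omega=(\omega_0,\omega_1,\dots)\in\{0,1\}^{\mathbb N}$. A *block* of generation $k$ is an interval $I=[jn^{-k},(j+1)n^{-k}]\subset[0,1]$ with $j$ an integer. Its *children* $I_1,\dots,I_n$ are the blocks of generation $k+1$ inside it, listed from left to right.

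For a nondegenerate closed interval $J\subset[0,1]$, let $N_J$ be the compact metrizable space of families $(x_I)_{I\subset J}$ of *labels* $x_I\in\Sigma$ satisfying
$$x_I=F_{\omega_k}(x_{I_1},\dots,x_{I_n})\qquad\text{for every block }I\subset J\text{ of generation }k.$$
Write $N=N^\omega=N_{[0,1]}$.

**Lemma 2.** *(a) For a block $I$ of generation $k$, the label $x_I$ maps $N_I$ onto $\Sigma_{\omega_k}$.*

*(b) For $r<s<t$, restriction is a homeomorphism $N_{[r,t]}\to N_{[r,s]}\times N_{[s,t]}$.*

*(c) Let $a*_sb\in N_{[r,t]}$ agree with $a$ on $[r,s]$ and with $b$ on $[s,t]$, where $a*_rb=b$ and $a*_tb=a$. Then $a*_sb$ is jointly continuous in $(a,s,b)$.*

*Proof.* (a) Use (2.5) to label the descendants of $I$ successively by points of leg 1.

(b) The blocks lying in neither half contain $s$ in their interiors, so they form a decreasing chain. Given all other labels, their labels must satisfy equations $y_k=f_k(y_{k+1})$ with $f_k:\Sigma\to\Sigma$ being $\frac12$-Lipschitz. If the chain is finite, its last label is already determined. In either case there is exactly one solution. So restriction is a continuous bijection.

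(c) Let $(a_j,s_j,b_j)\to(a,s,b)$, and let $c$ be a limit point of $a_j*_{s_j}b_j$. Then $c$ agrees with $a*_sb$ on all blocks not containing $s$. In all large generations, a block containing $s$ has exactly one child containing $s$. By (2.4), the two families agree on these blocks too. By the recursion, they agree everywhere. ∎

For $q\in N$, let $\bar q$ be the first coordinate of the label $q_{[0,1]}$. The map $q\mapsto\bar q$ is onto $[0,1]$.

An *object* is a finite ordered product $A=N_{J_1}\cdots N_{J_m}$. Its *length* $|A|$ is the sum of the lengths of the $J_i$. The empty product is a point. Juxtaposition $AB$ denotes the ordered product of objects. We identify objects that differ by subdividing factors as in Lemma 2(b).

Lay the intervals $J_i$ end to end along a time axis $[0,|A|]$. Cutting at time $t$ gives a factorization $A=A'A''$. The splice $a*_tb$ has the $A'$-coordinate of $a$ and the $A''$-coordinate of $b$. It is jointly continuous in $(a,t,b)$.

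A set $K=\{a'\}\times A''$ is a *cylinder*, of *time* $t$ and *length* $|K|=|A|-t$. These numbers are determined by $K$, since every $N_J$ is nondegenerate. We also regard $K$ as the object $A''$. Write $\langle a\rangle_u$ for the cylinder of length $u$ containing $a$. Define a retraction $r_K:A\to K$ by $r_K(b)=a*_tb$, for any $a\in K$.

The definitions and the continuity of splicing give the following facts.

- Intersecting cylinders are nested.
- The cylinder $\langle a\rangle_u$ depends continuously on $(a,u)$. Hence the cylinders form a compact space on which length is continuous.
- The point $r_K(b)$ is jointly continuous in $(K,b)$.

For $a\in A$ and $0\le\theta\le1$, write $r_a^\theta$ for the retraction onto $\langle a\rangle_{\theta|A|}$. This is a homotopy from the constant map $a$ to the identity. In particular, objects are continua.

## 4. The obstruction to chainability

In this section $X$ is a hereditarily indecomposable continuum. Call a surjection $\pi:X\to N^\omega$ *cylindrical* if it maps every subcontinuum onto a cylinder. Its *root map* $X\to\Sigma$ is $x\mapsto\pi(x)_{[0,1]}$.

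The *time* of a subcontinuum is the time of its image. A subcontinuum of time $t$ has a well-defined label on each block in $[0,t]$. If $K$ has time $s<t\le1$, let $\mathcal L_t(K)$ be the set of its subcontinua of time $t$.

**Lemma 3.** *The family $\mathcal L_t(K)$ is compact, connected and covers $K$. Every cylinder of time $t$ in $\pi(K)$ is the image of one of its members.*

*Proof.* For $x\in K$, the subcontinua of $K$ containing $x$ form an arc ordered by inclusion, by hereditary indecomposability. Along this arc, time varies continuously and monotonically from 1 to $s$. So the compact set $\{(x,M):x\in M\in\mathcal L_t(K)\}$ projects onto $K$ with connected fibres, and is therefore connected. All the assertions follow. ∎

Consider two cylindrical maps $\pi:X\to N^\omega$ and $\pi':X\to N^{\omega'}$, possibly equal. A *pair at time $t$* is a pair $(K,K')$ of subcontinua of time $t$. Times and labels are computed with $\pi$ on the first side and with $\pi'$ on the second.

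A *matching rule* is a class of pairs, called *matched*, that contains $(X,X)$ and has the following property. For each matched pair $(K,K')$ at time $s$ and each $t\in(s,1]$, at least one of the following holds:

- every member of $\mathcal L_t(K)$ is matched with some member of $\mathcal L_t(K')$;
- every member of $\mathcal L_t(K')$ is matched with some member of $\mathcal L_t(K)$.

A *continuation* of $(K,K')$ is a matched pair $(M,M')$ at a later time with $M\subset K$ and $M'\subset K'$. By Lemma 3, when continuing from time $s$ to time $t$ we may prescribe the $N_{[s,t]}$-coordinate arbitrarily on at least one side. Call that side *free*. A pair *splits* a block if its two labels there are far.

**Lemma 4.** *Suppose a matched pair at the right endpoint of $I_{18}$ splits at least 17 of $I_1,\dots,I_{18}$. Then it has a continuation to the right endpoint of $I$ that splits $I$.*

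*Proof.* The two values of $V$ are far by (2.1). Continue across the stretches one at a time. On each stretch, prescribe on the free side the control given by (2.2) or (2.3). This needs only labels on leg 1, which are available by Lemma 2. The two outputs remain far at every step. ∎

**Proposition 5.** *If $X$ admits a cylindrical map, then $X$ is not chainable.*

*Proof.* Let $u$ be the root map, and take $\pi'=\pi$. Fix a map $h:X\to[0,1]$ and $\delta>0$. Put $\mu(K)=\min h(K)$. Call a pair matched if
$$|\mu(K)-\mu(K')|\le\delta .$$

This is a matching rule. By Lemma 3, the values of $\mu$ on $\mathcal L_t(K)$ and $\mathcal L_t(K')$ form intervals $[\mu(K),r]$ and $[\mu(K'),r']$. Say $r\le r'$. Each $v$ in the first interval is within $\delta$ of $\max(v,\mu(K'))$, which lies in the second.

The *gain* of a continuation is $\mu(M)+\mu(M')-\mu(K)-\mu(K')$. Gains lie in $[0,2]$ and add along successive continuations. Consider the following statement.

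> $S(\eta)$: For every block $I$, every matched pair at its left endpoint has a continuation to its right endpoint that splits $I$ or gains at least $\eta$.

*$S(\delta)$ holds.* Let $t$ be the right endpoint of $I$, and assume $\mu(K)\ge\mu(K')$. Choose $M\in\mathcal L_t(K)$ with $\mu(M)=\mu(K)$. Choose $M'\in\mathcal L_t(K')$ whose label on $I$ is far from that of $M$; one of the labels $\mathbf e_1,\mathbf e_2$ will do. If $\mu(M')\le\mu(K')+\delta$, then $(M,M')$ is matched and splits $I$. Otherwise, by connectedness, some $M''\in\mathcal L_t(K')$ has $\mu(M'')=\mu(K')+\delta$. Then $(M,M'')$ is matched and gains $\delta$.

*$S(\eta)$ implies $S(2\eta)$.* Apply $S(\eta)$ successively to $I_1,\dots,I_{18}$. If two of these steps each gain at least $\eta$, continue arbitrarily to the end of $I$. Otherwise at least 17 children are split, and Lemma 4 applies.

Thus $S(\eta)$ holds for some $\eta>2$. Applied to $(X,X)$, it gives a matched pair that splits $[0,1]$. Taking minimum points of $h$ on the two members, we get $x,x'$ with $|h(x)-h(x')|\le\delta$ and $\|u(x)-u(x')\|>1/3$.

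Let $\delta\to0$. By compactness, $h$ identifies two points whose $u$-values are at least $1/3$ apart. Since $u$ is uniformly continuous and $h$ was arbitrary, $X$ is not chainable. ∎

**Proposition 6.** *A given $X$ admits cylindrical maps onto $N^\omega$ for at most countably many $\omega$.*

*Proof.* Let $\pi,\pi'$ be cylindrical maps with root maps $u,u'$, and suppose $\omega_k\ne\omega'_k$. Call a pair matched if its members intersect. They are then nested, and the smaller side is free by Lemma 3. So this is a matching rule.

Every matched pair at the left endpoint of a block of generation $k$ has a continuation splitting that block. Indeed, the free side prescribes whichever of $\mathbf e_7,\mathbf e_8$ is available to it, and this point is at distance 1 from every label available to the other side. By Lemma 4 and induction, the same holds in generations $k-1,\dots,0$.

Hence two intersecting subcontinua have far labels on $[0,1]$, and so $\sup_x\|u(x)-u'(x)\|>1/3$. Since $C(X,\Sigma)$ is separable, the result follows. ∎

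It remains to construct, for each $\omega$, a hereditarily indecomposable continuum that satisfies Theorem 1(a) and has a cylindrical map onto $N^\omega$. We fix $\omega$ until the end of §7.

## 5. Regular maps

A nondegenerate cylinder $K$, regarded as an object, begins with a factor $N_{[\rho,\rho']}$. The number $\rho=\rho(K)$ is unaffected by subdivision. For small $\eta>0$ and $w\in N_{[\rho,\rho+\eta]}$, let $K[w]$ be the set of points of $K$ that begin with $w$. These are exactly the subcylinders of length $|K|-\eta$. The phrase *for all short $w$* means for all such $w$ with $\eta$ below some positive bound, which may depend on $K$.

A map $f:A\to B$ of objects is *regular* if it maps every cylinder onto a cylinder and, at every nondegenerate cylinder $K$, does one of the following.

- It *copies*: $fK$ is nondegenerate, $\rho(fK)=\rho(K)$, and $f(K[w])=(fK)[w]$ for all short $w$.
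- It *pins*: some point $z\in B$ lies in $f(K[w])$ for all short $w$.

Constant maps and inclusions of cylinders are regular. So is the restriction $K\to fK$ of a regular map. A composite $gf$ of regular maps is regular: it copies at $K$ if $f$ copies at $K$ and $g$ copies at $fK$, and otherwise it pins.

Let $E$ be an object. A continuous family of cylinders $K(e)\subset A$, $e\in E$, is *admissible* if either

1. all $K(e)$ contain a common point, or
2. $K(e)=\{\iota(e)\}\times A''$ for a fixed cut $A=A'A''$ and a regular map $\iota:E\to A'$.

Admissibility is preserved by precomposition with regular maps.

**Lemma 7.** *Let $f:ED\to A$ be a map. Suppose each $f(e,\cdot)$ is regular and the images $K(e)$ of these maps form an admissible family. Then $f$ is regular.*

*Proof.* Cylinders inside a set $\{e\}\times D$ are covered by the hypothesis. Any other cylinder is $C\times D$, with $C$ a nondegenerate cylinder of $E$. Its image is $\bigcup_{e\in C}K(e)$. In case 1, this union is the longest of these nested cylinders, and $f$ pins. In case 2, the union is $\iota(C)\times A''$, and $f$ copies or pins as $\iota$ does. ∎

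In particular, a product $f\times g$ of regular maps is regular whenever $g$ is onto. Hence *deletions*, the projections that omit some factors of an object, are regular. So are the retractions $r_K$.

**Lemma 8.** *Let $f:A\to Y$ and $g:B\to Y$ be regular, and let $K\subset A$ and $L\subset B$ be cylinders.*

*(a) Every subcylinder of $fK$ is the image of a subcylinder of $K$.*

*(b) Suppose $fK=gL$, $a\in K$, $b\in L$ and $f(a)=g(b)$. There is a path $(u(s),v(s))$ from $(0,0)$ to $(|K|,|L|)$, nondecreasing in both coordinates, along which $f\langle a\rangle_{u(s)}=g\langle b\rangle_{v(s)}$.*

*Proof.* For $a\in K$, the function $\phi(u)=|f\langle a\rangle_u|$ is continuous and nondecreasing, from $0$ to $|fK|$. This gives (a).

For (b), define $\psi(v)=|g\langle b\rangle_v|$ likewise. On each segment $u+v=s$ in $[0,|K|]\times[0,|L|]$, the function $\phi(u)-\psi(v)$ has a zero. Take the zero with largest $u$. Monotonicity of $\phi$ and $\psi$ shows that $u(s)$ and $v(s)$ are nondecreasing. Their sum is $s$, so they are continuous. Finally, cylinders of equal length through $f(a)$ coincide. ∎

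**Lemma 9.** *Let $U_1,\dots,U_m$ be an open cover of an object $A$, and let $c$ be a point of an object $B$. There are a regular surjection $(\gamma_1,\gamma_2):G\to AB$ and open sets $W_i\subset G$ with pairwise disjoint closures such that $\gamma_1(\overline{W_i})\subset U_i$, and $\gamma_2=c$ outside $\bigcup_iW_i$.*

*Proof.* Choose maps $\lambda_i:A\to[0,1]$ with supports in $U_i$ and with $\max_i\lambda_i\equiv1$. Choose surjections $\xi_i:[0,1]\to[0,1]$ with pairwise disjoint supports. On $G=ANB$ put
$$\theta(a,q)=\sum_i\lambda_i(a)\xi_i(\bar q),\qquad \gamma(a,q,b)=\big(a,\ r_c^{\theta(a,q)}(b)\big).$$
Let $W_i$ be the set where $\lambda_i(a)\xi_i(\bar q)>0$.

For fixed $a$, the map is regular by case 1 of Lemma 7. Its image is $\{a\}\times B$, because $\theta(a,\cdot)$ attains 1. By case 2, $\gamma$ is regular. The other assertions are immediate. ∎

**Lemma 10.** *For every open cover $\mathcal O$ of an object $E$, there is a regular surjection $\gamma:E'\to E$ such that $\gamma^{-1}\mathcal O$ has a finite open refinement of order at most two.*

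*Proof.* Call a map $u$ from an object $A$ to a metric space *thin* if, for each $\varepsilon>0$, there are a regular surjection $\gamma:A'\to A$ and a finite open cover of $A'$ of order at most two whose members have $u\gamma$-images of diameter less than $\varepsilon$. Every map to the tree $\Sigma$ is thin.

We claim that if $u$ on $A$ and $v$ on $B$ are thin, then $u\times v$ on $AB$ is thin. After precomposing with a product of regular surjections, we may assume that $A$ and $B$ themselves have suitable covers $\{U_i\}$ and $\{V_j\}$. Choose $c\in V_0$, and remove $c$ from all other $V_j$. Apply Lemma 9, and consider the open sets
$$G_{i0}=\big(\gamma_1^{-1}U_i\cap\gamma_2^{-1}V_0\big)\setminus\bigcup_{k\ne i}\overline{W_k},\qquad G_{ij}=W_i\cap\gamma_2^{-1}V_j\quad(j\ne0).$$

A point of $\overline{W_i}$ lies exactly in those $G_{ij}$, for this $i$, with its $\gamma_2$-value in $V_j$. A point outside all the $\overline{W_i}$ lies exactly in those $G_{i0}$ with its $\gamma_1$-value in $U_i$. So these sets form a cover of order at most two. Since $\gamma(G_{ij})\subset U_i\times V_j$, the claim follows.

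Cut every factor of $E$ at the multiples of $n^{-k}$. Let $u_k$ list the labels of all the resulting full blocks of generation $k$. It is a product of maps to $\Sigma$ and constant maps, so it is thin. It determines all labels of generation at most $k$, so the diameters of its fibres tend uniformly to zero.

Fix $k$ so that these diameters are less than a Lebesgue number of $\mathcal O$. By compactness, every set with sufficiently small $u_k$-image lies in a member of $\mathcal O$. Thinness of $u_k$ completes the proof. ∎

## 6. Amalgamation

A *coupling* of cylinders $K\subset A$ and $L\subset B$ is a map $(\alpha,\beta):D\to A\times B$ from an object, with $\alpha,\beta$ regular, $\alpha D=K$ and $\beta D=L$. For example, the two deletions on $KL$ form a coupling.

If $\varphi$ couples $A$ and $B$, then
$$\varphi_{K,L}:=(r_K\times r_L)\varphi$$
couples $K$ and $L$. Conversely:

**(6.1)** Every coupling of $K,L$ has the same image as $\varphi_{K,L}$ for some coupling $\varphi$ of $A,B$.

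To see this, let $s,t$ be the times of $K,L$. On $ABD$ define $\varphi(a,b,y)=(a*_s\alpha(y),\ b*_t\beta(y))$. Each coordinate is a product of regular surjections.

**Lemma 11.** *The images of any two couplings $(\alpha_i,\beta_i):D_i\to A\times B$, $i=1,2$, of $A$ and $B$ intersect.*

*Proof.* Let $\mathcal P$ be the set of pairs of cylinders $C_i\subset D_i$ for which
$$\alpha_1C_1\supset\alpha_2C_2\quad\text{and}\quad\beta_1C_1\subset\beta_2C_2,$$
or for which both reverse inclusions hold. It is compact and contains $(D_1,D_2)$. Choose a member minimizing $|C_1|+|C_2|$.

Both inclusions are equalities. Otherwise, by Lemma 8(a), we could shrink the cylinder with the strictly larger image and stay in $\mathcal P$. If either $C_i$ is a point, we are therefore done. Suppose neither is.

If all four maps copy, then $\rho(C_1)=\rho(C_2)$, and $(C_1[w],C_2[w])\in\mathcal P$ for short $w$. This contradicts minimality.

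By symmetry, we may now assume that $\beta_1$ pins at $C_1$, with point $z$. Choose $y_2\in C_2$ with $\beta_2(y_2)=z$. Then choose $y_1\in C_1$ with $\alpha_1(y_1)=\alpha_2(y_2)$. Lemma 8(b) gives subcylinders $C_i'\ni y_i$ of slightly smaller total length with $\alpha_1C_1'=\alpha_2C_2'$. Both $\beta_1C_1'$ and $\beta_2C_2'$ contain $z$, so they are nested. Thus $(C_1',C_2')\in\mathcal P$, again a contradiction. ∎

**Lemma 12.** *Let $K(e)\subset A$ and $L(e)\subset B$, $e\in E$, be admissible families. Let $O_1,\dots,O_m$ be an open cover of $E$ of order at most two, and let $\varphi^i:D_i\to A\times B$ be couplings of $A,B$. Then $\bigcup_eK(e)$ and $\bigcup_eL(e)$ have a coupling each of whose values lies in the image of $\varphi^i_{K(e),L(e)}$ for some $i$ and some $e\in O_i$.*

*Proof.* Adding an empty set if necessary, assume $m\ge2$. Put $D=D_1\cdots D_m$. For $i<j$, Lemma 11 gives $p\in D_i$ and $p'\in D_j$ with $\varphi^i(p)=\varphi^j(p')$. For $\theta\in\mathbb R$ and $y=(y_1,\dots,y_m)\in D$, define
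$$\psi^{ij}_\theta(y)=\begin{cases}\varphi^i\big(r_p^{\min(1,-\theta)}(y_i)\big),&\theta\le0,\\[2pt] \varphi^j\big(r_{p'}^{\min(1,\theta)}(y_j)\big),&\theta\ge0.\end{cases}$$
This is continuous in $(\theta,y)$. Each $\psi^{ij}_\theta$ has regular coordinates, and its image contains $\varphi^i(p)$. For $|\theta|\ge1$, both coordinates are onto.

Let $(\lambda_i)$ be a partition of unity subordinate to $(O_i)$. The closed sets $\{\lambda_i+\lambda_j=1\}$, $i<j$, cover $E$. For $e$ in such a set, $q\in N$ and $y\in D$, put
$$\Psi(e,q,y)=\psi^{ij}_{\,4\lambda_j(e)+2\bar q-3}(y).$$
Two of these closed sets overlap only where some $\lambda_k$ equals 1. There, both formulas give $\varphi^k(y_k)$. So $\Psi$ is well defined and continuous on $END$. Moreover, $\Psi(e,q,y)$ always lies in $\varphi^k(D_k)$ for some $k$ with $\lambda_k(e)>0$.

Fix $e$. The coordinates of $\Psi(e,\cdot,\cdot)$ are regular by case 1 of Lemma 7. As $q$ varies, the subscript covers a closed interval of length 2, which contains some $\theta$ with $|\theta|\ge1$. Hence $\Psi(e,\cdot,\cdot)$ couples $A$ and $B$. By Lemma 7 again,
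$$(e,q,y)\mapsto(r_{K(e)}\times r_{L(e)})\Psi(e,q,y)$$
is the required coupling. ∎

For the next two lemmas, fix regular surjections $f:A\to Y$ and $g:B\to Y$ with $Y$ nondegenerate. Fix also an open set $U\subset A\times B$ containing
$$Z=\{(a,b):f(a)=g(b)\}.$$

A pair of cylinders $(K,L)$ is *feasible* if it has a coupling with image in $U$. A coupling $\varphi$ of $A,B$ *serves* $(K,L)$ if $\varphi_{K,L}$ has image in $U$. The pairs served by a given $\varphi$ form an open set. By (6.1), a pair is feasible exactly when some coupling serves it. So feasibility is an open condition.

**Lemma 13.** *Every pair of cylinders with $fK=gL$ is feasible.*

*Proof.* Suppose not. By compactness, there is an infeasible pair with $fK=gL$ that minimizes $|K|+|L|$. The cylinder $fK$ is nondegenerate, since otherwise $K\times L\subset U$.

It suffices to find admissible families $K(e),L(e)$, $e\in E$, with unions $K,L$, such that every pair $(K(e),L(e))$ is feasible. Indeed, $E$ is then covered by open sets on each of which a single coupling serves. By Lemma 10, after precomposition with a regular surjection, we may take this cover finite and of order at most two. Lemma 12 then makes $(K,L)$ feasible, a contradiction.

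*Suppose $f$ copies at $K$ and $g$ copies at $L$.* Then $\rho(K)=\rho(L)=\rho$. For small $\eta$, use the families $K[w]$ and $L[w]$ on $E=N_{[\rho,\rho+\eta]}$. They are admissible and $f(K[w])=g(L[w])$. These pairs are feasible by minimality.

*Otherwise, by symmetry, $f$ pins at $K$, with point $z$.* Use the family $K[w]$ on $E=N_{[\rho(K),\rho(K)+\eta]}$, with $\eta$ so small that every $f(K[w])$ contains $z$. Choose $b\in L$ with $g(b)=z$. For $0<\kappa<1$, the function
$$\chi_\kappa(v)=(1-\kappa)\,|g\langle b\rangle_v|+\kappa\,|fK|\,v/|L|$$
is an increasing homeomorphism $[0,|L|]\to[0,|fK|]$. Put
$$L_\kappa(w)=\langle b\rangle_{v},\qquad\text{where }\chi_\kappa(v)=|f(K[w])| .$$

This family is continuous and its members contain $b$, so it is admissible. The nested cylinders $f(K[w])$ have union $fK$, so the longest of them equals $fK$. For the corresponding $w$ we have $L_\kappa(w)=L$.

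As $\kappa\to0$, with $w$ allowed to vary, every limit point of the pairs $(K[w],L_\kappa(w))$ has the form $(K[w'],L')$ with $b\in L'\subset L$ and $|f(K[w'])|=|gL'|$. Both images contain $z$, so they are equal. Such a pair is feasible by minimality. By openness and compactness, all the pairs $(K[w],L_\kappa(w))$ are feasible once $\kappa$ is small. ∎

**Lemma 14.** *For every $(a,b)$ in some neighbourhood of $Z$, there is a coupling $(\alpha,\beta)$ of $A,B$ with image in $U$ such that $\beta(\alpha^{-1}(a))=\{b\}$.*

*Proof.* Call a coupling of two cylinders *pointed* if $\beta(\alpha^{-1}(a))=\{b\}$. This depends only on its image.

For $(a,b)\in Z$, Lemmas 8(b) and 13 give a monotone path of feasible pairs
$$(K_s,L_s)=\big(\langle a\rangle_{u(s)},\langle b\rangle_{v(s)}\big),\qquad0\le s\le1,$$
from $(\{a\},\{b\})$ to $(A,B)$. By openness and compactness, the pairs stay feasible if we perturb $(a,b)$ slightly and replace $u(s)$ by $(1-\kappa)u(s)+\kappa s|A|$ with $\kappa>0$ small. So every $(a,b)$ in a neighbourhood of $Z$ has such a path with $u$ strictly increasing. Fix one.

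By uniform continuity and a Lebesgue number argument, there is $\sigma>0$ with the following property. If $s<s'\le s+\sigma$, a single coupling $\varphi^1$ serves all the pairs $(\langle x\rangle_{u(s)},\langle y\rangle_{v(s)})$ with $x\in K_{s'}$ and $y\in L_{s'}$. This is because these pairs are uniformly close to $(K_{s'},L_{s'})$.

The pair $(K_0,L_0)$ has a pointed coupling in $U$. It remains to pass from $s$ to $s'$ as above. Use (6.1) to choose $\varphi^0$ such that $\varphi^0_{K_s,L_s}$ is pointed and has image in $U$. Choose $a'\in K_{s'}\setminus K_s$. On $E=NK_{s'}L_{s'}$ define
$$\iota_1(q,x,y)=r_{a'}^{\max(0,1-2\bar q)}(x),\qquad \iota_2(q,x,y)=r_b^{\max(0,2\bar q-1)}(y),$$
where the retractions are taken in the objects $K_{s'}$ and $L_{s'}$. By Lemma 7, this is a coupling of $K_{s'},L_{s'}$. At every point, $\iota_1=a'$ or $\iota_2=b$.

The families $K(e)=\langle\iota_1e\rangle_{u(s)}$ and $L(e)=\langle\iota_2e\rangle_{v(s)}$ are admissible, with unions $K_{s'}$ and $L_{s'}$. On the closed set $E_0=\iota_1^{-1}(K_s)$ they equal $K_s$ and $L_s$. Let $O_0\supset E_0$ be the open set on which $\varphi^0$ serves, and let $O_1=E\setminus E_0$.

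Lemma 12 gives a coupling of $K_{s'},L_{s'}$ in $U$. A value with first coordinate $a$ can arise only from some $e\in E_0$. It therefore lies in the image of $\varphi^0_{K_s,L_s}$, and its second coordinate is $b$. ∎

**Proposition 15.** *For every nondegenerate object $Y$ and $\varepsilon>0$, there is $\delta(Y,\varepsilon)>0$ with the following property. Let $f:A\to Y$ and $g:B\to Y$ be regular surjections, and suppose $d(f(a),g(b))\le\delta(Y,\varepsilon)$. Then $A,B$ have a coupling with*
$$d(f\alpha,g\beta)<\varepsilon,\qquad\beta(\alpha^{-1}(a))=\{b\}.$$

*Proof.* Apply Lemma 14 three times.

First apply it to two copies of $\mathrm{id}_Y$, with $U=\{d<\varepsilon/3\}$. The resulting neighbourhood of the diagonal determines $\delta(Y,\varepsilon)$. We obtain a coupling $(\sigma,\tau):D\to Y\times Y$ with $d(\sigma,\tau)<\varepsilon/3$, and a point $y\in D$ sent to $(f(a),g(b))$.

Next apply it to $\tau$ and $g$ at $(y,b)$. We obtain a coupling $(\xi,\zeta):D'\to D\times B$ with $d(\tau\xi,g\zeta)<\varepsilon/3$, and a point $y'\in D'$ sent to $(y,b)$.

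Finally apply it to $f$ and $\sigma\xi$ at $(a,y')$. We obtain a coupling $(\alpha,\gamma)$ of $A,D'$ with $d(f\alpha,\sigma\xi\gamma)<\varepsilon/3$ and $\gamma(\alpha^{-1}(a))=\{y'\}$. Put $\beta=\zeta\gamma$. ∎

## 7. The limit continuum

Consider an inverse sequence of nondegenerate objects $A_k$ with regular surjective bonding maps $p_k^m:A_m\to A_k$. Its limit $X$ is a continuum. Write $\pi_k(x)=x_k$ for the projections.

Call the sequence *rich* if for every $k$ and $\varepsilon>0$ there is $\delta>0$ with the following property.

> Let $g:B\to A_k$ be a regular surjection, let $x\in X$ and $b\in B$ satisfy $d(g(b),x_k)<\delta$, and let $\eta>0$. Then there are $m>k$ and a regular surjection $h:A_m\to B$ with $d(gh,p_k^m)<\varepsilon$ and $d(h(x_m),b)<\eta$.

**Lemma 16.** *There is a rich sequence with $A_0=N$.*

*Proof.* Once $A_k$ has been constructed, choose for each $j\ge1$ a countable uniformly dense subset of the set of regular surjections from the $j$-fold product $N\cdots N$ to $A_k$. A *task* is a tuple $(k,g,\varepsilon,\eta)$, where $g:B\to A_k$ is one of the chosen maps and $\varepsilon,\eta$ are positive rationals. We add one term per task, arranging that every task is eventually treated.

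Suppose the current last term is $A_l$, with $l\ge k$. Consider the compact set
$$T=\{(a,b)\in A_l\times B:\ d(p_k^l(a),g(b))\le\delta(A_k,\varepsilon)\}.$$
For each $(a,b)\in T$, take a coupling $(\alpha,\beta)$ from Proposition 15. By compactness of its domain, there is $0<\kappa<\eta/2$ such that
$$d(\alpha(y),a)<2\kappa\ \Longrightarrow\ d(\beta(y),b)<\eta/2 .$$
Cover $T$ by the $\kappa_i$-neighbourhoods of finitely many points $(a_i,b_i)$, with corresponding couplings $(\alpha_i,\beta_i):D_i\to A_l\times B$.

Repeated use of Proposition 15 over $A_l$ gives an object $A_{l+1}$ and regular surjections $p_l^{l+1}:A_{l+1}\to A_l$ and $\gamma_i:A_{l+1}\to D_i$, with every $\alpha_i\gamma_i$ as close to $p_l^{l+1}$ as we wish. We require
$$d(\alpha_i\gamma_i,p_l^{l+1})<\kappa_i,\qquad d(p_k^l\alpha_i\gamma_i,p_k^{l+1})<\varepsilon .$$
The maps $h_i=\beta_i\gamma_i$ satisfy $d(gh_i,p_k^{l+1})<2\varepsilon$. If $x$ lies in the eventual limit and $d(x_k,g(b))\le\delta(A_k,\varepsilon)$, then $(x_l,b)$ lies in the $i$th neighbourhood for some $i$. For that $i$ we have $d(h_i(x_{l+1}),b)<\eta$.

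Now let $g:B\to A_k$ be any regular surjection, with $d(g(b),x_k)<\delta(A_k,\varepsilon)$. Choose a deletion $\sigma:N\cdots N\to B$ and a point $\tilde b$ over $b$. Approximate $g\sigma$ within $\varepsilon$ by a chosen map $g'$, closely enough that $d(g'(\tilde b),x_k)<\delta(A_k,\varepsilon)$. The tasks for $g'$ provide maps $h$ such that $d(g\sigma h,p_k^m)<3\varepsilon$, with $\sigma h(x_m)$ arbitrarily near $b$. So the sequence is rich. ∎

**Lemma 17.** *In a rich sequence, every $\pi_k$ maps subcontinua onto cylinders. Consequently, $X$ is hereditarily indecomposable.*

*Proof.* Let $M\subset X$ be a subcontinuum and put $S=\pi_k(M)$. Let $C$ be the shortest cylinder containing $S$, and let $t$ be its time. We may assume $C$ is nondegenerate. Cut $A_k=A'A''$ at a time $t'>t$. The projection of $S$ to $A'$ then has diameter $\Delta>0$.

We claim that $S$ projects onto $A''$. Fix $c\in A''$. Apply Lemma 9 to $c$ and a cover of $A'$ by sets of diameter less than $\Delta/2$. Richness gives maps $H:X\to G$ with $\gamma H$ arbitrarily close to $\pi_k$. For a close enough approximation, $H(M)$ lies in no single $W_i$. Being connected, it does not lie in their union. Hence $c\in\gamma_2H(M)$. Letting the error tend to zero proves the claim.

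Given $y\in C$, choose $y'\in S$ with the same $A''$-coordinate. Then $y'=y'*_{t'}y$ and $y=y'*_ty$. By uniform continuity of splicing, $y'\to y$ as $t'\downarrow t$. So $S=C$.

Two intersecting subcontinua of $X$ now have nested images in every $A_k$. One of the two inclusions holds for infinitely many $k$, and therefore holds in $X$. ∎

**Lemma 18.** *Let $K$ be a nondegenerate subcontinuum of the limit of a rich sequence. After finitely many degenerate terms are omitted, the cylinders $K_k=\pi_k(K)$ form a rich sequence with limit $K$.*

*Proof.* The restricted bonding maps are regular surjections, and their limit is $K$. Fix $k$ with $K_k$ nondegenerate, and fix $\varepsilon>0$.

Cut $A_k=A'A''$ slightly after the time of $K_k$, so that the fibres of the projection $K_k\to A''$ have diameter less than $\varepsilon$. Choose $\varepsilon'>0$ such that:

- points of $K_k$ whose $A''$-coordinates are within $\varepsilon'$ are at distance less than $\varepsilon$;
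- the projection of $K_k$ to $A'$ has diameter greater than $2\varepsilon'$.

Take $\delta$ from the richness of $(A_k)$, for a tolerance that forces errors less than $\varepsilon'$ in both coordinates.

Let $g=(g',g''):B\to K_k$ be a regular surjection. Let $x\in K$ and $b\in B$ satisfy $d(g(b),x_k)<\delta$. The map $\mathrm{id}\times g'':A'B\to A_k$ is a regular surjection sending $(g'(b),b)$ to $g(b)$. Richness gives a regular surjection $(h',h):A_m\to A'B$ such that $(h',g''h)$ is within $\varepsilon'$ of $p_k^m$ in both coordinates, with $h(x_m)$ as near $b$ as we wish.

By the second condition on $\varepsilon'$, the map $h'$ is nonconstant on $K_m$. So the cylinder $(h',h)(K_m)$ has the form $C\times B$. Hence $h|K_m$ is a regular surjection onto $B$. By the first condition, $d(gh,p_k^m)<\varepsilon$ on $K_m$. ∎

**Lemma 19.** *Let $X,X'$ be the limits of rich sequences $(A_k),(B_k)$. For any $x\in X$ and $x'\in X'$, some homeomorphism $X'\to X$ sends $x'$ to $x$.*

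*Proof.* We choose terms $Y_0,Y_2,\dots$ from $(A_k)$ and $Y_1,Y_3,\dots$ from $(B_k)$, with increasing indices. Write $q_j:Y_{j+2}\to Y_j$ for the bonding map, $P_j$ for the projection of the relevant limit onto $Y_j$, and $o_j\in Y_j$ for the image of $x$ or $x'$. We also choose regular surjections $h_j:Y_{j+1}\to Y_j$ and positive numbers $\varepsilon_j,\delta_j$ such that
$$d(h_j(o_{j+1}),o_j)<\delta_j,\qquad d(h_jh_{j+1},q_j)<\varepsilon_j. \tag{7.1}$$

Start with $Y_0=A_0$. Suppose $Y_0,\dots,Y_j$ and $h_0,\dots,h_{j-1}$ are given. There are finitely many composites of $h$'s and $q$'s with domain $Y_j$, counting the identity. Choose $\varepsilon_j$ so that each of them sends $\varepsilon_j$-close points to $2^{-j}$-close points. Let $\delta_j\le\varepsilon_j$ be a richness constant for $Y_j$ and $\varepsilon_j$.

For $j=0$, apply richness of $(B_k)$ to the deletion $B_0Y_0\to B_0$ and the point $(x'_0,o_0)$. Composing with the deletion onto $Y_0$ gives $Y_1$ and $h_0$. For $j\ge1$, apply richness at $Y_{j-1}$ with $g=h_{j-1}$, $b=o_j$ and $\eta=\delta_j$. This gives $Y_{j+1}$ and $h_j$, and establishes (7.1).

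For any composite $c$ with domain $Y_j$, comparison with $ch_jh_{j+1}h_{j+2}P_{j+3}$ gives
$$d\big(ch_jP_{j+1},\ cq_jh_{j+2}P_{j+3}\big)\le2^{-j}+2^{-j-1}.$$
For $j\ge i$ of the same parity, let $q_i^j:Y_j\to Y_i$ be the bonding map. The estimate shows that $q_i^jh_jP_{j+1}$ converges uniformly as $j\to\infty$. The limits are compatible with the bonding maps. For even $i$ they define a map $H:X'\to X$, and for odd $i$ a map $H':X\to X'$.

Summing the estimate gives
$$d(cP_jH,\ ch_jP_{j+1})\le2^{1-j}$$
for even $j$, and likewise for $H'$ and odd $j$. So, for even $i\le j$, consecutive maps in the list
$$P_iHH',\qquad q_i^jh_jP_{j+1}H',\qquad q_i^jh_jh_{j+1}P_{j+2},\qquad P_i$$
are within $2^{1-j}$ of each other. Letting $j\to\infty$ gives $HH'=\mathrm{id}$. Symmetrically, $H'H=\mathrm{id}$. The first inequality in (7.1) gives $H(x')=x$. ∎

## 8. Proof of Theorem 1

For each $\omega\in\{0,1\}^{\mathbb N}$, let $X^\omega$ be the limit of a rich sequence with $A_0=N^\omega$, given by Lemma 16. By Lemma 17, it is a nondegenerate hereditarily indecomposable continuum, and $\pi_0:X^\omega\to N^\omega$ is cylindrical. Lemmas 18 and 19 give property (a).

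Every chainable continuum is a continuous image of the pseudo-arc $P$ [8, 17]. If (b) failed, there would therefore be a surjection $P\to X^\omega$. Its composite with $\pi_0$ would be cylindrical. This contradicts Proposition 5, since $P$ is hereditarily indecomposable and chainable.

Finally, by Proposition 6, each homeomorphism class contains $X^\omega$ for only countably many $\omega$. Hence $2^{\aleph_0}$ classes occur. ∎
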